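\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bR}{\mathbb R}
\newcommand{\bN}{\mathbb N}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\bx}{\mathbf x}
\newcommand{\bt}{\mathbf t}
\newcommand{\sM}{\mathsf M}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\NC}{\operatorname{NC}}
\newcommand{\eh}{{\textstyle\frac12}}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\newtheorem*{TheoremA}{Theorem A}
\theoremstyle{definition}
\newtheorem{Remark}[Lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Non-Collision Singularities of Positive Measure for Pair Potentials Obeying the Coulomb Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
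\maketitle

\begin{abstract}
In quantum mechanics, an $n$-body system has a global dynamics as soon as its pair potentials are dominated by the Coulomb potential. The classical counterpart would be global existence for almost all initial conditions. We show that this counterpart is false. We construct smooth pair potentials on $\bR^3\setminus\{0\}$ for which a set of initial conditions of positive Lebesgue measure escapes to infinity in finite time. The potentials satisfy the Coulomb estimates for any prescribed number of derivatives. Their singularity can even be weaker, and their decay faster, than any prescribed power. They are not central.
\end{abstract}

\section{Introduction and Main Result}\label{sec:intro}

Let $n$ particles of masses $m_i>0$ move in $\bR^3$ according to the Hamiltonian function
\[
H(q,p)=\sum_{i}\frac{\|p_i\|^2}{2m_i}+\sum_{i<j}V_{i,j}(q_i-q_j),
\qquad V_{i,j}\in C^\infty(\bR^3\setminus\{0\},\bR).
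\]
Denote by $T(x)\in(0,\infty]$ the escape time of the initial condition $x$. The singular set $\Sing:=\{x\mid T(x)<\infty\}$ splits into the \emph{collisions}, for which $q(t)$ converges as $t\nearrow T(x)$, and the set $\NC$ of \emph{non-collision singularities}.

For Newtonian gravitation, $\NC$ can be non-empty \cite{Xia,Ge2,Xue}. Whether $\Sing$ always has measure zero is the first of Simon's problems \cite{Si}. Collisions have measure zero for all $n$. This is due to Saari \cite{Sa1}, and to Fleischer and Knauf \cite{FK2} for a wide class of potentials, which need not be central. For $n=4$ the set $\NC$ has measure zero, too \cite{Sa2}. Knauf \cite{Kn} proved this for all central pair potentials whose derivatives up to order two obey suitable power bounds. The most recent result, by Quaschner \cite{Qu}, allows any $n$, provided that the diverging subsystems consist of four bodies each and have different asymptotic directions. The articles \cite{FK2,Kn,Qu} rest on the method of Poincar\'e surfaces of decreasing size from \cite{FK1}.

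The quantum mechanical question was settled for all $n$ by Kato \cite{Kato}, and there only the size of the potentials matters. Our main result is that no bound of this kind suffices in classical mechanics.

\begin{TheoremA}
Let $\alpha>0$ and $A\in\bN$. There exist $n\in\bN$, positive masses and pair potentials $V_{i,j}\in C^\infty(\bR^3\setminus\{0\},\bR)$ with
\begin{equation}\label{bound}
\|D^lV_{i,j}(q)\|\le \|q\|^{-\alpha-l}\,(1+\|q\|)^{-A}\qquad(q\neq0,\ 0\le l\le A),
\end{equation}
such that the initial conditions with $T(x)<\infty$ and $\lim_{t\nearrow T(x)}\|q(t)\|=\infty$ have positive Lebesgue measure.
\end{TheoremA}

\begin{Remark}[Theorem A]\quad
\begin{enumerate}
\item For $\alpha=1$ all forces are bounded by the inverse square law.
\item For $\alpha<2$ and $A\ge2$ the potentials meet all conditions of \cite[Definition 1.1]{Kn}, except that they are not central. We do not claim the virial conditions of \cite{FK2}. The theorem does not decide Simon's problem for Newton's potential itself.
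\item The number $n$ depends on $\alpha$ and $A$, and it is very large.\hfill$\Diamond$
\end{enumerate}
\end{Remark}

The system consists of three groups of bodies:
\begin{itemize}
\item $N$ \emph{targets} of mass one, which escape to infinity;
\item a \emph{messenger}, that is, a tight pair of bodies of mass $\mu/2$ each. It visits the targets in turn and accelerates them at the expense of its own potential energy;
\item a \emph{station} of $36$ bodies of mass one, which contracts to a point. It detects the other bodies through very weak forces and corrects the aim of the messenger.
\end{itemize}
The obstacle is Liouville's theorem. The aim, the internal state of the messenger and the state of the station must become ever more precise. However, the number of these \emph{cold} coordinates does not depend on $N$, whereas the phase space volume available to each target grows. For large $N$ there is thus room for all orbits. The task is to build, from pair forces alone, a mechanism that uses this room and loses only a summable fraction of the orbits.

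Several ideas are borrowed. A binary as energy source and a messenger occur in \cite{MM,Ge1}, and point billiards in \cite{FKM,Kn}. Moving most of a set by cutting it into small cubes is as in Katok \cite{Katok}. Jets of Poincar\'e maps were perturbed in \cite{KT} and, by general potentials, in \cite{CM}. The station acts like a Maxwell demon that undoes its measurements, in the sense of Bennett \cite{Be}.

The article is organized as follows. Section \ref{sec:model} deduces Theorem A from a statement about one stage of the motion. Section \ref{sec:billiard} constructs the reference orbit. In Section \ref{sec:local} we realize symplectic maps inside a cluster by pair potentials. Section \ref{sec:remote} contains the central step: the station can exert any sufficiently weak interaction on a few distant bodies, to any polynomial accuracy. In Section \ref{sec:aim} this is used to guide the messenger, and Section \ref{sec:stage} assembles a stage. Section \ref{sec:open} lists consequences and questions.

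\section{Reduction to a Piecewise Affine Model}\label{sec:model}

Fix integers $B\ge3$ and $B'$ with $\alpha B>A$ and $\alpha B'>4B+A$, and set $\lambda:=2^B$. The motion is divided into stages $k\ge k_0$. In stage $k$ we use
\[
\delta:=2^{-k},\qquad \tau:=\delta^B,\qquad L:=1/\tau,\qquad R:=\delta^{B'},\qquad \gamma:=\tau/L .
\]
The duration of the stage and the size of the station are of order $\tau$. The distances of the targets are of order $L$, and the size of the messenger is of order $R$. Let $r$ be a fixed power of $\delta$ with
\begin{equation}\label{r}
r\le\gamma^{50},\qquad r^{1/2}\le\delta^3R/L,\qquad r^{1/2}\le L^{-\alpha-A-5},
\end{equation}
and put
\[
\nu:=r^{200},\qquad \nu':=r^{250},\qquad \sigma:=\delta^{-1/2}\nu .
\]
None of these exponents depends on $N$.

A $k$-dependent family of maps is \emph{bounded} if it is bounded in every $C^l$ norm on a fixed domain. An error is \emph{negligible} if it can be made smaller than any prescribed power of $\delta$. Constants may depend on $N$ and on the mesh $\varepsilon$ below. In estimates for orbits and for potentials, $O(\cdot)$ may also hide a power of $k$.

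Stage $k$ contributes three kinds of potentials:
\begin{equation}\label{kinds}
\begin{array}{lll}
\text{within the station:}&\|q\|\asymp\tau,&\|D^lV\|=O\big((\delta\tau)^{-l}\big),\\
\text{among messenger and targets:}&\|q\|\asymp R,&\|D^lV\|=O\big(L^4(\delta R)^{-l}\big),\\
\text{between station and the others:}&\|q\|\asymp L,&\|D^lV\|=O\big(r^{1/2}L^{4-l}\big).
\end{array}
\end{equation}
These contributions are locally finite in $\bR^3\setminus\{0\}$. By the choice of $B$, $B'$ and $r$, they satisfy \eqref{bound} if $k_0$ is large.

Let $\Lambda\in{\rm GL}(d,\bR)$ and $\varepsilon>0$. Consider a translate of the cubical grid of mesh $\varepsilon$, and number its cubes meeting $[-1,1]^d$ as $\cQ_0,\dots,\cQ_J$. A \emph{rearrangement} is such a grid, together with vectors $\bt_j$ that move the centers of the $\cQ_j$ to pairwise different points of $2\varepsilon\bZ^d$ and satisfy
\[
\Lambda(\cQ_j+\bt_j)\subseteq[-\eh,\eh]^d .
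\]
Our stages will imitate the maps $\bx\mapsto\Lambda(\bx+\bt_j)$, $\bx\in\cQ_j$.

\begin{Proposition}[One stage]\label{prop}
For each odd $N\ge5$ there are
\begin{itemize}
\item a mass $\mu>0$ and $\Lambda\in{\rm GL}(d,\bR)$, where $d-6N$ and $2^{21N}|\det\Lambda|$ are bounded above independently of $N$,
\item for large $k$, compact pieces $\cS_k$ of hypersurfaces, with non-empty interior, and continuous maps $\bx_k:\cS_k\to[-1,1]^d$,
\end{itemize}
with the following property. For $\varepsilon>0$ and $k_0$ large, choose successively for $k=k_0,k_0+1,\dots$ any rearrangement. Then there are potentials for stage $k$, obeying \eqref{kinds}, such that every point of $\cS_k$ whose $\bx_k$ has distance at least $k^{-2}$ from the grid hyperplanes reaches $\cS_{k+1}$ in time $O(\tau)$. Meanwhile $\|q\|\asymp L$ in the center of mass frame. These orbit segments are transversal to $\cS_k$ and do not depend on the choices made in other stages.
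\end{Proposition}

\begin{proof}[Proof of Theorem A]
Take $N$ so large that $|\det\Lambda|<4^{-d}$. As $\varepsilon\to0$, the number of $\varepsilon$-cubes with center in $2\varepsilon\bZ^d$ contained in $\Lambda^{-1}[-\eh,\eh]^d$ is asymptotic to $|\det\Lambda|^{-1}(2\varepsilon)^{-d}$. For small $\varepsilon$ this exceeds $(2/\varepsilon+2)^d\ge J+1$. Fix such an $\varepsilon$. Then every translate of the grid admits a rearrangement.

Normalize the flux measure on $\cS_{k_0}$ to one. Assume that the stages before $k$ have been constructed. Then $\bx_k$ is a measurable function of those initial conditions that have not yet been discarded. For a uniformly random translate of the grid, a given point is $k^{-2}$-close to a grid hyperplane with probability at most $2d/(\varepsilon k^2)$. So for some translate the initial conditions with this property have measure at most $2d/(\varepsilon k^2)$. We use that translate and discard them.

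For large $k_0$ the total loss is less than one. The remaining orbits pass through all $\cS_k$ in finite time, and $\|q(t)\|\to\infty$. By transversality they fill a set of positive Lebesgue measure.
\end{proof}

The rest of the proof concerns Proposition \ref{prop}. Time is now measured in the unit $\tau$. Unless stated otherwise, lengths inside the station are measured in the unit $\tau$, and all other lengths in the unit $L$.

\section{A Self-Similar Point Billiard}\label{sec:billiard}

Here the messenger is a single point of mass $\mu$. When it meets target $i$, the state is $s=(Q,P,t)\in\bR^{6N+1}$. It consists of the positions and momenta of the targets and of the time, where $P_i$ includes the momentum of the messenger.

A \emph{leg} from $i$ to $j\ne i$ is a free motion determined by its duration $\vartheta$. The messenger has velocity $u=P_j+(Q_j-Q_i)/\vartheta$, and target $i$ has velocity $P_i-\mu u$. The total kinetic energy $K$ on the leg is the sum of $\frac{\mu}{2(1+\mu)}\|u-\dot Q_i\|^2$ and of terms independent of $\vartheta$. Therefore
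\begin{equation}\label{twist}
\big\langle u-\dot Q_i,\,Q_j-Q_i\big\rangle>0\quad\text{implies}\quad \partial K/\partial\vartheta\neq0 .
\end{equation}
In that case we may prescribe $K$ instead of $\vartheta$.

Let $I(s)\in\bR^9$ consist of total momentum, center of mass at time zero and angular momentum. It is conserved. We put $\Gamma:=I^{-1}(0)$ and $\mathcal D(Q,P,t):=(\lambda Q,\lambda^2P,t/\lambda)$.

\paragraph{Charts.} Consider all free motions of the $N+1$ points near a given leg. Take the plane through $0$ orthogonal to the reference velocity of the messenger relative to target $i$. Let $t$ be the time at which their relative position crosses that plane, $b^-\in\bR^2$ the crossing point, and $\eta^-\in\bR^2$ the relative momentum along the plane. Define $s^-=(Q,P,t)$ as above, with $Q_i$ the center of mass of the two. Then $(s^-,K,b^-,\eta^-)$ are canonical coordinates, with $K$ conjugate to $t$. Target $j$ similarly gives $(s^+,K,b^+,\eta^+)$. Legs are characterized by $b^-=b^+=0$.

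Under \eqref{twist} the matrix $\{b^-,b^+\}$ of Poisson brackets is invertible. Indeed, up to sign and transposition it equals $\partial b^+/\partial\eta^-$. A vector in the kernel would be a variation of $u$ parallel to $Q_j-Q_i$ that leaves $K$ stationary. So $\{b^-=b^+=0\}$ is a symplectic manifold with canonical coordinates $(s^\pm,K)$. In particular, for fixed $K$ the map $s^-\mapsto s^+$ preserves volume.

\begin{Lemma}[Reference orbit]\label{lem:billiard}
For odd $N\ge5$ there are $\mu>0$, a state $s_*\in\Gamma$ at time $-1$, and legs $0,\dots,M-1$ with kinetic energies $K_\ell$, satisfying \eqref{twist}, such that:
\begin{enumerate}
\item The legs lead from $s_*$ to $\mathcal Ds_*$ and back to the initial target. So they extend to a $\mathcal D$-invariant orbit on $t<0$.
\item The derivative of the final state with respect to $(K_1,\dots,K_{M-1})$ is onto the tangent space of the manifold $\Gamma$.
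\item For fixed $K_\ell$, the derivative $F:T_{s_*}\Gamma\to T_{s_*}\Gamma$ of $\mathcal D^{-1}$ of the final state has $|\det F|=\lambda^{19-9N}$.
\item The points meet only as prescribed, and they avoid the origin. On each leg every point has non-zero velocity, and all but finitely many positions on its segment are not visited by it at any other time.
\end{enumerate}
\end{Lemma}

\begin{proof}
Call a leg \emph{slow} if we parametrize it by $\vartheta$, and \emph{fast} if we parametrize it by the weight $\mu/\vartheta$. In both cases the map $s^-\mapsto s^+$ is smooth up to $\mu=0$. There a slow leg is a free motion of the targets. A fast leg takes no time; it adds the weight times $Q_j-Q_i$ to $P_j$ and subtracts it from $P_i$. A \emph{round} is an Euler circuit of fast legs in the complete graph, which exists since $N$ is odd. For $\mu=0$ it acts as $P\mapsto P+\mathcal AQ$. Here $\mathcal A$ can be any symmetric $N\times N$ matrix with negative off-diagonal entries that annihilates $\mathbf 1=(1,\dots,1)$.

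Choose $c_1,\dots,c_N\in\bR^3$ with sum zero, any three linearly independent, and $\langle c_i,c_i-c_j\rangle>0$ for $i\ne j$. Points near a sphere will do. After a rotation, the three coordinate vectors $c^1,c^2,c^3\in\bR^N$ are orthogonal. Fix $-1<t_1<t_2<t_3<-1/\lambda$. We use a round at each $t_h$. The four remaining intervals of $[-1,-1/\lambda]$ are covered by slow legs $1\to2\to1\to2\to1$.

Let $\rho_1,\rho_2,\rho_3$ be piecewise affine on $t<0$, with $\rho_a(t/\lambda)=\lambda\rho_a(t)$ and corners at $\lambda^{\bZ}t_h$. Take $\rho_a(t_h)$ close to $1/|t_h|$, and such that the three ratios $\rho_a(t_3)/\rho_a(t_1)$ are different. As $1/|t|$ is strictly convex, $Q^a=\rho_ac^a$ is an orbit for $\mu=0$. Its matrices $\mathcal A_h$ have the $c^a$ as eigenvectors and are close to positive multiples of the projection onto $\mathbf 1^\perp$. The orbit lies in $\Gamma$ and satisfies 1.

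For $\mu=0$ the dynamics is linear and symplectic. The symplectic complement of the variations produced by the weights consists of the solutions $\xi$ of the same linear system with
\[
\langle Q_i-Q_j,\xi_i-\xi_j\rangle=0\quad\text{at }t_1,t_2,t_3\qquad(i<j).
\]
Subtract a translation and a boost, so that $\sum\xi_i=0$. Then $\xi_i(t_h)=\Omega_hQ_i(t_h)$ with skew matrices $\Omega_h$. The entry $\Omega_h^{ba}$ is the value at $t_h$ of a quotient $\tilde\rho/\rho_a$, where $\tilde\rho$ solves the same scalar equation as $\rho_a$. Their Wronskian is constant, so
\[
\Omega^{ba}_{h+1}-\Omega^{ba}_h={\rm const}_{ab}\,\frac{t_{h+1}-t_h}{\rho_a(t_h)\rho_a(t_{h+1})}\qquad(h=1,2).
\]
As the ratios are different, skew symmetry forces $\Omega_1=\Omega_2=\Omega_3$. So the complement has dimension nine. Hence the weights, together with the last duration, move the final state onto $T\Gamma$.

The manifold $\Gamma$ depends smoothly on $\mu$ and is $\mathcal D$-invariant. So the implicit function theorem gives 1.\ for small $\mu>0$, and surjectivity persists. The hypothesis in \eqref{twist} holds on fast legs because $\vartheta$ is small, and on slow legs because all distances between targets increase. The passage from durations to energies is thus triangular and invertible, which gives 2.

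The legs preserve volume and $I$. The map $\mathcal D$ has determinant $\lambda^{9N-1}$ and acts on $I$ with determinant $\lambda^{18}$. This gives 3.

For 4., first take $\mu=0$ and equal $\rho_a$. A leg from $i$ to $j$ then lies in the plane spanned by $c_i$ and $c_j$. It misses the origin and the other targets, and different legs lie on different lines. Even within a round, each target has positive radial velocity. These properties persist under the small perturbations made.
\end{proof}

\section{Operations within a Cluster}\label{sec:local}

Consider at least three free bodies, in their center of mass configuration space with the mass inner product. Fix a reference motion $q_0+tv$ such that no three of the velocities $v_i$ are collinear. A \emph{window} is a time interval in which this motion has no collision.

A nearby free motion crosses the hyperplane $q_0+v^\perp$ at a time $t$ and a point $q_0+w$. Let $p$ be the $v^\perp$-component of its velocity, and $e$ the excess of its kinetic energy over the reference value. With $y:=(w,p)$, the variables $(y,e,t)$ are canonical coordinates on the space of free motions. We call a symplectic map defined near $y=e=0$ \emph{autonomous} if it preserves $e$. It then commutes with translations of $t$.

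A \emph{gate} is a pair potential $W(q_i-q_j)$ supported near a piece of the reference segment of that pair. Different gates are passed in time intervals separated by gaps. A sequence of gates maps incoming to outgoing free motions, and this map is autonomous.

\begin{Lemma}[Jets]\label{lem:jets}
Let $\Psi$ be a bounded family of autonomous maps with $\Psi(0)\to0$. In any window, and for any given order, there is for large $k$ a bounded family of gates, bounded in number, whose map agrees with $\Psi$ to that order at $0$.
\end{Lemma}

\begin{proof}
For a pair $i,j$ and $\hat e\in\bR^3$ write $\langle\hat e,q_i-q_j\rangle=\langle u,q\rangle$. The vectors $\hat e\perp v_i-v_j$ give a plane $U_{ij}\subseteq v^\perp$ of vectors $u$. The vector $\hat e=v_i-v_j$ gives $u_{ij}\perp U_{ij}$, which is neither parallel nor orthogonal to $v$.

The $U_{ij}$ span $v^\perp$. For if all $\xi_i-\xi_j$ are parallel to $v_i-v_j$, then similarity of triangles shows $\xi\in\bR v$. Also, $U_{ij}$ is not orthogonal to $U_{jl}$.

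For a unit vector $u\in U_{ij}$ put $w_u:=\langle u,q-q_0\rangle$. Let $\varsigma$ be the coordinate of $q_i-q_j$ along the segment that equals time on the reference motion. Below, $\chi$ is smooth and supported in a prescribed part of the window.

\emph{1. Linear maps of $y$.} The gate $\eh\chi(\varsigma)w_u^2$ fixes the reference motion. Its linearization is $\ddot w_u=-\chi w_u$, so it acts by a matrix of ${\rm SL}(2,\bR)$ on the $u$-components of $(w,p)$.

Every such matrix occurs. Indeed, the dependence on $\chi$ is a submersion, since the quadratic forms $(w+tp)^2$ span all binary quadratic forms. Its image is dense, as approximations of three delta functions show. Finally, the product of two open dense subsets is the whole group. By submersivity, $\chi$ can be chosen bounded for bounded matrices.

Suppose that a Lie algebra contains all quadratic forms in $\varphi\in\mathcal E_1$ and all quadratic forms in $\psi\in\mathcal E_2$, for two spaces of linear forms with $\{\mathcal E_1,\mathcal E_2\}\neq0$. By $\{\varphi^2,\psi^2\}=4\{\varphi,\psi\}\varphi\psi$ it contains those in $\mathcal E_1+\mathcal E_2$. Hence our copies of ${\rm SL}(2,\bR)$ generate the symplectic group of $y$. By Baire's theorem, each compact subset is covered by products of boundedly many bounded factors.

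\emph{2. The remaining linear maps.} Take a weak gate $\chi(\varsigma)\ne0$ that causes no time delay on the reference motion. We take it so weak that no other gate is touched during its passage. The speed $\dot\varsigma$ then satisfies $\int(\dot\varsigma^{-1}-1)\,d\varsigma=0$. By convexity $\int(\dot\varsigma^{-3}-1)\,d\varsigma>0$, so the delay has non-zero derivative with respect to the incoming speed.

The linearization is therefore the time one map of $c(\varphi(y)+e)^2$, with $c\neq0$ and a linear form $\varphi\ne0$; here we use the position of $u_{ij}$. Composing and conjugating with the maps of Step 1, we get the time one map of $e\varphi'(y)+ce^2$ for any $\varphi'\neq0$. Products of four of these give the whole Heisenberg group generated by the $e\varphi'$ and $e^2$, boundedly on bounded sets. Together with Step 1, this yields all linear autonomous maps.

\emph{3. Higher orders.} Let $\Psi(0)=0$ and $j\ge3$, and assume the claim for order $j-2$. If $\int\chi=1$ and the next $j$ moments of $\chi$ vanish, then the gate $c\chi(\varsigma)w_u^j$ agrees to order $j-1$ with the time one map of $c\langle u,w\rangle^j$. Conjugation by linear autonomous maps turns this into $c(\varphi(y)+c'e)^j$, with any $\varphi\neq0$ and $c'$. Finitely many such powers span the homogeneous polynomials of degree $j$.

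Now realize $\Psi$, followed by the required conjugating maps and their inverses, all to order $j-2$. The total error of order $j-1$ is the Hamiltonian vector field of a homogeneous polynomial of degree $j$ in $(y,e)$. Insert the new gates between the conjugating maps. Their effect at this order is linear in the coefficients $c$, so the error can be cancelled.

\emph{4. The base point.} To first order in $c$, the gates $c\chi(\varsigma)w_u$ and $c\chi(\varsigma)$ move $0$ in all directions of $\{e=0\}$. So some product $S$ of them, with $c=O(|\Psi(0)|)$, has $S(0)=\Psi(0)$. Realize $S^{-1}\Psi$ first, and then $S$.
\end{proof}

A \emph{local operation} is a composition of boundedly many maps of two types:
\begin{itemize}
\item[(a)] bounded families of autonomous maps with $\Psi(0)\to0$;
\item[(b)] linear symplectic maps of $y$ whose norm is at most a power of $1/\delta$.
\end{itemize}
It has \emph{size} $\delta^c$ on a set of states if $(y,e)=O(\delta^c)$ before and after each factor.

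\begin{Lemma}[Local operations]\label{lem:local}
In any window the following maps can be realized, up to negligible errors, by gates with $\|D^lW\|=O(\delta^{-l})$.
\begin{enumerate}
\item A local operation of size $\delta^c$, $0<c\le1$. The gates can be supported within distance $\delta^{c'}$ of the reference segments, for any $0<c'<c$.
\item A \emph{conditional operation}. Here one coordinate of $y$ equals $(j+O(\delta^{1/2}))\Delta$, where $\Delta\le\delta$ is a power of $\delta$ and $j$ a bounded integer. In case $j$ a local operation $\Psi_j$ of size $\delta^{1/2}$ is applied. The $\Psi_j$ must not involve that coordinate and its conjugate, except for adding a constant to the conjugate.
\end{enumerate}
The orbits stay in a prescribed fixed neighborhood of the reference motion.
\end{Lemma}

\begin{proof}
1. For type (a), apply Lemma \ref{lem:jets} with high order. For type (b), the polar decomposition reduces the claim to $S^m$, where $S$ is bounded and diagonal, and $m=O(k)$. By Lemma \ref{lem:jets}, we can make the Poincar\'e map between the hyperplanes orthogonal to $v$ at the two ends of a window agree to high order with $(y,e,t)\mapsto(Sy,e,t+{\rm const})$.

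Shrink these gates in space by the factor $m$, keeping their heights, and place $m$ copies behind each other. The shrinking commutes with $S$, so we obtain $S^m$. The intermediate states are $O(\delta^c)$, as each coordinate varies monotonically. The changes of the reference hyperplane are of type (a).

While a pair passes one of its gates, it is $O(\delta^c)$-close to its segment. So the gate can be cut off at distance $\delta^{c'}$.

2. Choose $\zeta\in v^\perp$ such that no $\zeta_i-\zeta_l$ is parallel to $v_i-v_l$. By a map of type (b), magnify the coordinate to spacing $\delta^{1/4}$ and turn it into the position along $\zeta$. In case $j$ the state is now $O(\delta^{1/2})$-close to the reference motion translated by $j\delta^{1/4}\zeta$. For each pair, the translated segments are at mutual distances $\asymp\delta^{1/4}$. Apply 1.\ along each translate separately, with $c'=1/3$. Then undo the linear map.
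\end{proof}

One further gate cuts a connected set of states into separated pieces.

\begin{Lemma}[Cutting]\label{lem:cut}
Let $(w_1,p_1)$ and $(w_2,p_2)$ be two canonical pairs of $y$, and let $\mathrm{st}$ be a bounded step function with boundedly many jumps. Assume
\[
(y,e)=O(\delta),\qquad p_1=O(\delta^2),\qquad (w_2,p_2)=O(\sigma),
\]
and that $w_1/\delta$ has distance at least $\eh k^{-2}$ from the jumps. Then gates as above can add $\sigma\,\mathrm{st}(w_1/\delta)$ to $p_2$. The error is $O(\delta\sigma)$ in $(w_2,p_2)$, negligible in $p_1$, and $O(\sigma^2)$ in all other coordinates.
\end{Lemma}

\begin{proof}
After a linear conjugation, the pairs belong to an orthonormal basis $u_1,u_2$ of $U_{12}$. Smooth the jumps on the scale $k^{-2}/4$, and take
\[
W=-\sigma\,\chi(\varsigma)\,w_{u_2}\,\mathrm{st}(w_{u_1}/\delta),\qquad \textstyle\int\chi=1,\quad\int\varsigma\chi=0 .
\]
Along our orbits the last factor is locally constant, so there is no force along $u_1$. The force along $u_2$ is $\sigma\chi\,\mathrm{st}$, and the timing of the passage deviates by $O(\delta)$. The only other force is along $u_{12}$, and it is $O(\sigma^2)$.
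\end{proof}

\section{Operations at a Distance}\label{sec:remote}

The reference motion of the station is a free total collapse $tv$, $t<0$, with $q_0=0$. The \emph{station frame} is the inertial frame in which its center of mass rests at the origin and its coordinate $t$ is the origin of time. The states of all other bodies refer to this frame, in which they are near the orbit of Lemma \ref{lem:billiard}.

We single out one body of the station, the \emph{probe}. Since the velocities are not collinear, its position defines a surjection $v^\perp\to\bR^3$. We have $\dim v^\perp=104$, and we choose $98$ orthonormal directions in the kernel. Thus
\[
y=(y',a),\qquad y'\in\bR^{12},\qquad a=(a^1,a^2),
\]
where each \emph{bank} $a^i$ consists of $49$ canonical pairs that do not move the probe.

Fix a leg and six bodies outside the station that move freely on it. Let $z\in\bR^{36}$ be the deviation of their velocities, and of their positions extrapolated to time zero, from the reference values. Modulo the common center of mass, the free motions of these bodies and the station have the coordinates $(z,y',e,t)$ and $a$. This is a symplectic product.

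We normalize Poisson brackets and energies in the units of the station. Then $\{z,z\}=O(\gamma^2)$ and $\{z,e\}=O(1)$. So the Poisson tensor is bounded, whereas the symplectic form $\omega$ and the total energy are $\gamma^{-2}$ times bounded objects.

\begin{Lemma}[Remote operations]\label{lem:remote}
Let $\Psi$ be symplectic maps of $(z,y',e,t)$ that preserve total energy, with $(\Psi-\id)/r$ bounded. Then $\Psi\times\id_a$ can be realized in any time interval inside the leg, by potentials obeying \eqref{kinds}. For states with
\[
(z,y',e)=O(\delta),\qquad a=O(\nu'),
\]
the error is $O(\delta\nu')$ in all coordinates. Meanwhile the six bodies deviate from free motion by $O(r^{1/2})$.

If a coordinate of $y'$ equals $j\delta+O(\delta^2)$ with a bounded integer $j$, then $\Psi$ may depend on $j$.
\end{Lemma}

\begin{proof}
We use boundedly many local operations of size $\delta$, all with polynomially bounded Lipschitz constants. By Lemma \ref{lem:local} we may treat them as exact. In Steps 1--3, $O(\epsilon)$ means $\epsilon$ times a bounded family.

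\emph{1. Sensing.} Let $0<\kappa\le r^{1/2}$. Between the probe and one of the six bodies we put the potential $\kappa\gamma W$, in the units of the targets. Here $W$ is a fixed function, supported near a piece of the path of that body. By Lemma \ref{lem:billiard}.4, the piece can be chosen so that the support is not visited at other times.

In our units the resulting accelerations are $O(\kappa)$ inside the station and $O(\kappa\gamma)$ otherwise, and they are smooth in $(\kappa,\gamma)$. So the scattering map is
\[
\id+\kappa X_G+O(\kappa^2),\qquad G=\gamma^{-1}\textstyle\int W\,dt,
\]
where the integral is along the free motion, and the Hamiltonian vector field $X_G$ is bounded. The function $G$ does not depend on the position coordinates of the banks.

Let $(Q^0,Q^1,Q^2)$ be Cartesian coordinates whose first axis is the path. We use $W=\chi(Q^0)Q^1$ and $W=\eh\chi(Q^0)(Q^i)^2$, $i=1,2$, cut off away from the path. Then $G$ depends only on three moments of $\chi$. Hence exactly the same functions $\pm G$ are available in every time interval.

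For a linear form $\varphi$ in $y'$ put $g:=\{G,\varphi\}|_{a=0}$. At $\gamma=0$ and $y=e=0$ we obtain in this way every component of $\int\nabla W\,dt$ and of $\int t\,\nabla W\,dt$. Among them are
\[
\textstyle\int\chi\,dt,\qquad\int t\chi\,dt,\qquad\int\chi\,Q^i\,dt\quad(i=1,2).
\]
The first two determine the longitudinal motion. The others, taken for two bumps $\chi$ with different centers, determine the transversal motion. So there are $36$ functions $g$ which can replace $z$ as coordinates, uniformly for small $\gamma$. We subtract their reference values and write $m:=(g,y',e)\in\bR^{49}$.

\emph{2. Reading into a bank.} Let $(x,p)$ be one of the banks. If $m_i$ comes from $G$ and $\varphi$, let $C$ be the time one map of $p_i\varphi$. Apply sensing with $-G$, then $C$, then sensing with $G$, then $C^{-1}$. The result is $\id+\kappa X_{G\circ C-G}+O(\kappa^2)$. Here $G\circ C-G$ is the product of $p_i$ with a bounded function that equals $g$ at $a=0$. A translation of $x_i$ removes the reference value. If $m_i$ is a component of $(y',e)$, we simply use the time one map of $\kappa p_im_i$.

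Doing this for all $i$, and with either sign, we obtain maps
\begin{equation}\label{read}
S^\pm=\id\pm\kappa X_{\langle p,\tilde m\rangle}+O(\kappa^2),\qquad \tilde m\text{ bounded},\quad\tilde m|_{a=0}=m .
\end{equation}
The remainder differs from one use to the next, and we cannot invert it exactly. Instead we remove it by iteration.

\emph{3. Successive approximation.} Assume that the maps built so far act on $\{a=0\}$ as $(m,t)\mapsto(\Phi(m,t),a(m))$, with
\begin{equation}\label{induct}
\Phi-\Psi=O(\gamma^2\theta),\qquad a(m)=O(\gamma^2\theta).
\end{equation}
Initially this holds with $\Phi=\id$ and $\theta=r/\gamma^2\le\gamma^{48}$. We show how to replace $\theta$ by $\theta^{21/20}$.

All our maps are symplectic, preserve total energy and commute with translations of $t$. So $\Phi$ preserves $\omega$ up to $O(\theta^2)$. For $Y:=\Psi\circ\Phi^{-1}-\id$, the one-form $\omega(Y,\cdot)$ is $O(\theta)$ and independent of $t$. Its differential and its $dt$-component are $O(\theta^2)$. The Poincar\'e lemma gives a bounded function $h(m)$ with $Y=\theta X_h+O(\theta^2)$. Put
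\[
\kappa:=\theta^{5/9}\le r^{1/2},\qquad\rho:=\theta^{4/9}.
\]

\emph{First round.} We use the bank $a^1=(x,p)$ and the weights $(c_1,c_2,c_3)=(\frac12,-4,\frac92)$. They satisfy
\begin{equation}\label{rich}
\textstyle\sum c_j=1,\qquad\sum c_j/j=\sum c_j/j^2=0 .
\end{equation}
Let $U_j$ be the time one map of $\theta c_j\,h\big(x/(j\kappa)\big)$. It is conjugate to a map of type (a) by one of type (b). Apply, in this order,
\[
S^+,\ U_1,\ S^+,\ U_2,\ S^+,\ U_3,\ S^-,\ S^-,\ S^- .
\]
In the variables $\bar x=x/\kappa$, $\bar p=p/\rho$ and $\bar a^2=a^2/\rho$, formula \eqref{read} says that $S^\pm$ adds
\[
\pm m+O(\rho)\ \text{ to }\bar x,\qquad O(\rho)\ \text{ to }(\bar p,\bar a^2),\qquad
\pm\theta\textstyle\sum_i\bar p_iX_{m_i}+O(\kappa^2)\ \text{ to }(m,t).
\]
So in terms of the initial values, $U_j$ adds $-\frac{c_j}{j}\nabla h(m+\bar x/j)+O(\rho)$ to $\bar p$. After $U_j$ there follow $j$ more maps $S^-$ than maps $S^+$. The round therefore adds $O(\rho)$ to $(\bar x,\bar a^2)$, and it adds
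\begin{align*}
&\textstyle-\sum_j\frac{c_j}{j}\nabla h(m+\bar x/j)+O(\rho)&&\text{to }\bar p,\\
&\textstyle\theta\sum_{i,j}c_j\,\partial_ih(m+\bar x/j)\,X_{m_i}+O(\kappa^2)&&\text{to }(m,t).
\end{align*}
By \eqref{rich}, the first sum is $O(|\bar x|^2)$, and the second equals $X_h+O(|\bar x|^3)$. On the image of $\{a=0\}$ we have $\bar x,\bar p,\bar a^2=O(\rho)$. So after this round $\Phi-\Psi=O(\theta^{10/9})$ and $a=O(\theta^{8/9})$.

\emph{Second round.} On the image of $\{a=0\}$, write $a^1=\mathcal R(m)$ in terms of the current value of $m$, so that $\mathcal R=O(\theta^{8/9})$. Apply $S^+$ for the other bank $a^2=(x',p')$. This gives $x'/\kappa=m+O(\theta^{1/3})$. Translate $a^1$ by $-\mathcal R(x'/\kappa)$, using the Hamiltonian linear in $a^1$ that generates this translation. This is again a local operation. Then apply $S^-$.

The translation leaves $a^1=O(\theta^{10/9})$, and it changes $p'$ by $O(\theta^{16/9}/\kappa)=O(\theta^{11/9})$. All other net changes are $O(\kappa\theta^{8/9}+\kappa^2)=O(\theta^{10/9})$.

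\emph{Third round.} Do the same with the banks exchanged.

Now both quantities in \eqref{induct} are $O(\theta^{10/9})$, and $\theta^{10/9}\le\gamma^2\theta^{21/20}$. After boundedly many repetitions $\theta\le\delta\nu'$, and we stop.

\emph{4. Non-zero banks.} On a region $|a|\le C\theta^{8/9}$, the differential of each round in the unscaled variables differs from the identity by at most a constant times $\theta^{2/9}$. Indeed, in the first round $|\bar x|\le C\theta^{1/3}$, and the largest entry is $\partial p/\partial x$, of order $(\rho/\kappa)(|\bar x|+\rho)$. In the other rounds each factor is within a constant times $\theta^{8/9}/\kappa$ of the identity in $C^1$.

We have $\theta>\delta\nu'$ and $\theta^{2/9}\le\delta$ throughout. So a state with $a=O(\nu')$ is in these regions at the start of each round. Its difference from the state starting at $a=0$ changes by $O(\delta\nu')$ in total. This is the asserted error bound.

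Finally, only the $U_j$ and the translations depend on $\Psi$, and they involve the banks only. Lemma \ref{lem:local}.2 gives the conditional version.
\end{proof}

\section{Encounters and Aiming}\label{sec:aim}

The messenger now consists of its two bodies. Let bounded vectors $(d^j_1,\dots,d^j_{M-1})$ be given for $0\le j\le J$, and put $d^j_0=d^j_M=0$. Leg $M$ is leg $0$ of the next stage, so $K_M=\lambda^4K_0$.

We call $j$ the \emph{lane}. On leg $\ell$ in lane $j$, the relative position of the two bodies will be near a certain point. Within distance $\delta R/L$ of it, their potential will have the constant value $-K_\ell-\delta d^j_\ell$. For $\ell=0$ and $\ell=M$ the point does not depend on $j$. Let $\xi$ be the deviation from that point, extrapolated to time zero, and let $\pi$ be the conjugate momentum.

We apply the charts of Section \ref{sec:billiard} to the center of mass of the messenger, and we replace $K$ by $E:=K-K_\ell-\delta d^j_\ell$.

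\begin{Lemma}[Encounters]\label{lem:enc}
There are potentials obeying \eqref{kinds} such that a messenger with $\pi_1=j\sigma+O(\nu)$ uses lane $j$, and such that the following holds up to negligible errors. Each of the $M$ encounters of the stage preserves $(s,E,\xi,\pi)$ and acts by
\begin{equation}\label{enc}
(b^-,\eta^-)_{\ell+1}=(-r\eta^+,\;b^+/r)_\ell .
\end{equation}
This applies if $(s,E,\eta^+)$ deviates by $O(\delta)$ from its reference value, $b^+=O(r\delta)$ and $(\xi,\pi)=O(\sigma)$.
\end{Lemma}

\begin{proof}
We use the length unit $R$ and keep the unit of velocity. Denote the messenger bodies by $1,2$ and the target by $3$, in their center of mass frame.

\emph{Paths.} Take a ray from the origin that is not parallel to any incoming or outgoing relative velocity. On it choose points $z_0,\dots,z_M=2^{-B'}z_0$ of decreasing norm. In the encounter after leg $\ell$, let $q_1-q_2$ move monotonically from $z_\ell$ to $z_{\ell+1}$. For large $\mp t$, let $\eh(q_1+q_2)-q_3$ equal $t$ times the incoming, respectively outgoing, relative velocity. Include an interval in which the three bodies move freely with non-collinear velocities.

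Each of the curves $q_1-q_3$ and $q_2-q_3$ consists of two half-lines and a compact middle part. For a given pair, the half-lines of different legs and stages lie on different lines. Up to scaling there are finitely many curves, and curves in general position in $\bR^3$ do not meet. So we can arrange that all curves are embedded and avoid $0$. We can also arrange that each middle part is disjoint from the closure of the union of the other curves of that pair, from all stages.

\emph{Potentials.} Choose a force between $1$ and $2$, supported in a part of the free interval. The forces for the pairs $1,3$ and $2,3$ are then determined by the accelerations. Since $\dot q_1-\dot q_3$ and $\dot q_2-\dot q_3$ are independent there, we can make the total work of each of these two forces vanish.

Define each potential along its curve as minus the work done. Extend it affinely in the normal directions, with the prescribed gradient. The potentials with $3$ vanish near the half-lines. By conservation of energy, the potential of the pair $1,2$ can be normalized to equal $-K_\ell$ near $z_\ell$, for all $\ell$. Another part of the free interval serves as a window. The potentials are constant on fixed neighborhoods of its three segments.

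\emph{Lanes.} Choose $\zeta\in\bR^3$ nowhere tangent to the curves. For lane $j$, translate the three potentials so that $q_1$ and $q_2$ are displaced by $\pm\eh j\delta^{1/2}\zeta$. Add to the potential of the pair $1,2$ a function of the position along the ray, of size $O(\delta)$, which equals $-\delta d^j_\ell$ near $z_\ell$ and vanishes near the windows. Before the first and after the last window of the stage only lane $0$ is present.

The lanes have mutual distances $\asymp\delta^{1/2}$. Outside the neighborhoods of the windows we cut the potentials off at distance $\delta^{3/4}$ from their lanes. In the original units this gives \eqref{kinds}. Orbits deviating by $O(\delta)$ notice neither the cutoff, nor other lanes, nor the potentials of other encounters.

\emph{Gates.} For the incoming and the outgoing motion, the coordinates $y$ of Section \ref{sec:local} are, up to constant factors, $(b^\pm,\eta^\pm)$ and the internal deviations of the messenger at the crossing time. We include the potential energy in $e$. Then the desired map $\mathcal E$ preserves $(e,t)$ and is of type (b).

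The passages $\Phi_1$ into the window and $\Phi_2$ out of it are of type (a), in coordinates centered on the lane. By Lemma \ref{lem:local}.1 we realize $\Phi_2^{-1}\circ\mathcal E\circ\Phi_1^{-1}$ in the window of each lane, with $c=1$ and $c'=3/4$.

In the first encounter we insert after $\mathcal E$ the translation of $w$ from lane $0$ to lane $j$. It is made conditional on $\pi_1$ by Lemma \ref{lem:local}.2. In the last encounter we insert its inverse.
\end{proof}

By \eqref{enc}, a displacement of order $r$ before an encounter fixes the direction after it. Such displacements are within reach of Lemma \ref{lem:remote}. But we must also undo the magnification of errors by $1/r$.

On each leg put
\[
\hat b^+:=\{b^-,b^+\}^{-1}b^+,\qquad f:=(b^-,\hat b^+,\xi,\pi)\in\bR^{10},
\]
with the bracket of Section \ref{sec:billiard}. On $\{f=0\}$ the components of $f$ have canonical brackets. In the normalization of Section \ref{sec:remote}, these are multiplied by $\gamma^2$.

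The \emph{cold coordinates} are $f,y',e$, with unit $\nu$, and $a$, with unit $\nu'$. An error in them is called \emph{small} if it is $O(\delta^{1/4})$ in these units.

\begin{Lemma}[Linear maps of $f$]\label{lem:linear}
Let $f=O(r^{-5}\nu)$, and let the state be as in Lemma \ref{lem:remote}, with some canonical pair of $y'$ of size $O(\nu)$. Then one can apply to $f$ any bounded linear symplectic map, as well as
\[
\mathsf S:(b^-,\hat b^+)\mapsto(r^{-1/2}b^-,\,r^{1/2}\hat b^+).
\]
The error is $O(r^{-20}\nu')$ in $(f,y',e)$ and $O(\delta\nu')$ in $a$. The other coordinates change by $O(r)$.
\end{Lemma}

\begin{proof}
Let $(w,p)$ be that pair, and $\varphi$ a linear form in $f$. The time one maps of $\pm r\varphi p$ are remote operations. They conjugate the time one map of $cw^2$, which is of type (b), into those of $c(w\pm r\varphi)^2$. These Hamiltonians commute, and
\[
c(w+r\varphi)^2+c(w-r\varphi)^2-2cw^2=2cr^2\varphi^2 .
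\]
For $|c|\le r^{-3}$ we thus obtain the time one map of $2cr^2\varphi^2$, with error $O(r^{-4}\nu')$. This map fixes $\{f=0\}$ pointwise. Up to terms of order $r^{-2}|f|^2$, it acts on $f$ as a symplectic transvection and preserves $e$. Coefficients of order $r^{-1/2}$ are possible.

The map $\mathsf S$ is a product of four such transvections in each of its two planes, and the partial products have norm $O(r^{-2})$. A bounded symplectic map is a product of boundedly many bounded transvections. The quadratic terms are far smaller than $\nu'$, because $\nu^2=r^{150}\nu'$.
\end{proof}

From now on, one coordinate of $y'$ is called the \emph{register}.

\begin{Lemma}[Aiming]\label{lem:aim}
On leg $0$, let $s^--s_*$ and $E$ be $O(\delta)$. Let the register be $j\delta+O(\nu)$, let $\pi_1=j\sigma+O(\nu)$, and let the other cold coordinates be $O(1)$ in their units. With suitable potentials the orbit then reaches leg $M$, and there:
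\begin{enumerate}
\item Up to $O(r^{1/2})$, $E$ is unchanged, and $s^-$ is given by the point billiard with the kinetic energies $K_\ell+\delta d^j_\ell+E$.
\item All cold coordinates have their initial values, up to small errors.
\end{enumerate}
\end{Lemma}

\begin{proof}
As $\{b^-,b^+\}$ is invertible, on leg $\ell$ we can solve
\[
b^+=0\iff\eta^-=\cN^-_\ell(s^-,E,b^-),\qquad b^-=0\iff\eta^+=\cN^+_\ell(s^+,E,b^+).
\]
On that leg define
\[
\beta^+:=b^+-r\,\cN^-_{\ell+1}(s^+,E,-r\eta^+),\qquad
\beta^-:=b^-+r\,\cN^+_{\ell-1}(s^-,E,r\eta^-).
\]
By \eqref{enc} and Hadamard's lemma, an encounter gives
\begin{equation}\label{across}
\beta^-_{\ell+1}=r\,\sM_1\,b^-_\ell,\qquad b^+_{\ell+1}=r^{-1}\sM_2\,\beta^+_\ell .
\end{equation}
Here and below, the $\sM_i$ are bounded families of matrix functions of the state and of the parameters $\delta d^j$.

The functions $b^\pm$ and $\beta^\pm$ involve only the messenger and at most four targets. They are invariant under translations in space and time, and under boosts.

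We need a symplectic map $\Psi^+$ that takes $\{b^-=b^+=0\}$ to $\{b^-=\beta^+=0\}$. For $0\le\epsilon\le1$ put $\phi_\epsilon:=(b^-,\,b^++\epsilon(\beta^+-b^+))$. Solve $\{\phi_\epsilon,\phi_\epsilon\}\,c_\epsilon=-\partial_\epsilon\phi_\epsilon$ for $c_\epsilon$. The flow of the Hamiltonian $\langle c_\epsilon,\phi_\epsilon\rangle$ transports the zero sets of $\phi_\epsilon$, and it preserves energy. Its time one map $\Psi^+$ has $(\Psi^+-\id)/r$ bounded, and
\[
(b^-,\beta^+)\circ\Psi^+=(1+r\sM_3)(b^-,b^+).
\]
In the same way we obtain $\Psi^-$ with $(b^-,b^+)\circ\Psi^-=(1+r\sM_4)(\beta^-,b^+)$. Both are remote operations, conditional on the register. They preserve the other cold coordinates.

Before each encounter apply $\mathsf S$ and then $\Psi^+$. This gives $b^+=O(r\delta)$, as Lemma \ref{lem:enc} requires. After the encounter apply $\Psi^-$ and then $\mathsf S$. By \eqref{r}, the two messenger bodies stay where their potential is constant during all remote operations.

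By \eqref{across}, the five maps together multiply $(b^-,b^+)$ by
\[
\big[\mathsf S(1+r\sM_4)\mathsf S^{-1}\big]\;\mathrm{diag}(\sM_1,\sM_2)\;\big[\mathsf S^{-1}(1+r\sM_3)\mathsf S\big].
\]
Each factor is bounded, and it differs by $O(\delta)$ from its value on the reference orbit. The errors of Lemmas \ref{lem:remote} and \ref{lem:linear} are magnified by at most $r^{-2}$ outside the banks, and not at all in the banks. Since $\nu'=r^{50}\nu$, they are small.

So after $M$ encounters, $(b^-,\hat b^+)$ has been multiplied, up to small errors, by a bounded matrix that depends neither on the orbit nor on $j$. This matrix is symplectic. Indeed, it is the normal derivative, at the reference orbit, of a symplectic map between the symplectic submanifolds $\{b^-=b^+=0\}$. We undo it by Lemma \ref{lem:linear}. This proves 2.

Throughout, $b^\pm=O(r)$, and each operation moves the messenger, the targets and the station frame by $O(r^{1/2})$. With \eqref{twist} this proves 1.
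\end{proof}

\section{Passage through One Stage}\label{sec:stage}

Choose a second coordinate of $y'$, not conjugate to the register, and call it the \emph{counter}. Register, counter and $\pi_1$ are the \emph{pointers}.

Fix a linear projection $\Pi$ onto $T_{s_*}\Gamma\cong\bR^{6N-8}$. On leg $0$, let $\bx=\bx_k\in\bR^d$ consist of the \emph{warm} components $\Pi(s^--s_*)/\delta$ and of the cold coordinates other than the pointers, in their units. Thus $d-6N$ does not depend on $N$.

Let $\cS_k$ be the set of states for which the station time is at the midpoint of leg $0$, and
\begin{equation}\label{box}
\bx\in[-1,1]^d,\qquad |\text{pointers}|\le\nu,\qquad |I(s^-)|\le\delta^2,\qquad|E|\le\delta^2 .
\end{equation}
The position and the velocity of the station's center of mass play no role. For compactness we bound them by $k$, in the original units. Together with them, the quantities in \eqref{box} are coordinates on the hypersurface. So $\cS_k$ has non-empty interior. No gate is placed at that time, so the flow is free there, and transversal.

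\begin{Lemma}[Reading]\label{lem:reading}
Let a grid in $\bR^d$ be given, with bounded integer labels on its cubes. Let $\bx'$ arise from $\bx$ by a fixed linear change of the warm components and a fixed scaling of the cold ones. Assume that $\bx'$ is bounded and has distance at least $k^{-2}$ from the grid hyperplanes. Assume further that $I,E=O(\delta^2)$, that the counter and $\pi_1$ are $O(\nu)$, and that the register is $O(\delta)$.

Then one can add to the register $\delta$ times the label of the cube containing $\bx'$. The errors are small in the cold coordinates, and $O(r^{1/2})$ otherwise.
\end{Lemma}

\begin{proof}
Fix a component $\bx'_i$. Take a pair $(w_1,p_1)$ of $y'$ that contains neither it nor a pointer. We first copy $\bx_i'$ to $w_1$.

If the component is cold, we use the time one map of $\delta^{-1/4}\nu\,\bx'_i\,p_1$. For a coordinate of the station this is a local operation. For a component of $f$ it is conjugate to a remote operation by a scaling of $(w_1,p_1)$ of order $\delta^{-1/4}/r$.

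If the component is warm, then $\delta\bx'_i$ is, up to $O(\delta^2)$, a sum of linear forms $\varphi$ in the deviations of single bodies. We apply the time one maps of the $r\varphi p_1$, one after the other.

In each case a map of type (b) then gives $w_1=\delta(\bx'_i+O(\delta^{1/4}))$ and $p_1=O(\delta^2)$. By Lemma \ref{lem:cut} we add to the counter $\sigma$ times an integer that depends only on the grid interval of $\bx'_i$. Then we reverse the scaling and the copying. The copying commutes with translations of the counter, so only errors remain.

The error $O(\delta\sigma)$ in the counter and its conjugate is magnified by at most $\delta^{-1/4}$. The errors $O(\sigma^2)$ are magnified by at most $r^{-51}$. The errors of the remote operations are magnified by at most $r^{-2}$, and not at all in the banks. All of them are therefore small.

Do this for all $i$, choosing the integers so that their sum identifies the cube. Translate the register, conditionally on the counter. Finally repeat the first part with opposite signs, which resets the counter.
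\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}]
The change from the units of stage $k$ to those of stage $k+1$ acts on $s$ by $\mathcal D^{-1}$. It multiplies each cold coordinate, measured in its unit, by a constant that does not depend on $N$. (Note that $\hat b^+$ scales like a momentum.) We combine it with a constant symplectic scaling of each pointer and its conjugate, chosen so that the pointers are multiplied by $\eh$. Let $\Lambda_c$ be the resulting diagonal matrix for the other cold coordinates, and put
\[
\Lambda:=\mathrm{diag}(2F,\Lambda_c).
\]
By Lemma \ref{lem:billiard}.3,
\[
|\det\Lambda|=2^{6N-8}\lambda^{19-9N}|\det\Lambda_c| .
\]
As $\lambda\ge8$, the number $2^{21N}|\det\Lambda|$ is bounded independently of $N$.

Let a rearrangement be given. By Lemma \ref{lem:billiard}.2 there are bounded vectors $d^j$ whose first order effect on $\mathcal D^{-1}$ of the final state is $F$ applied to the warm part of $\bt_j$. For a point of $\cS_k$ with $\bx\in\cQ_j$, not $k^{-2}$-close to the grid hyperplanes, the stage runs as follows.
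\begin{enumerate}
\item On leg $0$, add $j\delta$ to the register by Lemma \ref{lem:reading}. Conditionally on it, add $j\sigma$ to $\pi_1$ by Lemma \ref{lem:remote}.
\item Pass to leg $M$ by Lemma \ref{lem:aim}. The warm components of $\bx_{k+1}$ are now those of $\Lambda(\bx+\bt_j)$, up to $O(\delta)$.
\item Conditionally on the register, subtract $j\sigma$ from $\pi_1$, and add the cold part of $\bt_j$ to the cold coordinates. For $y'$ and $a$ this is a conditional local operation. For $f$ it is, up to $O(\sigma^2)$, the remote operation generated by a linear form in $f$.

For $e$ we use a target not involved in the leg. Let $t_\times$ be the time, in the station frame, at which it crosses a plane transversal to its path. Then $\{e,t_\times\}=\pm1$, and $t_\times$ commutes with the other cold coordinates. So a multiple of $\nu t_\times$ generates the translation.
\item Take the vector $\bx'$ that consists of $(2F)^{-1}$ applied to the new warm components, and of the cold components in the old units. It equals $\bx+\bt_j+O(\delta^{1/4})$. So it lies well inside the cube of side $2\varepsilon$ concentric with $\cQ_j+\bt_j$. These cubes belong to one grid, and they are different for different $j$. Lemma \ref{lem:reading}, applied on leg $M$, thus lets us subtract $j\delta$ from the register.
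\item Scale the pointers and their conjugates, and change units.
\end{enumerate}

This takes boundedly many operations. We assign disjoint time intervals to them, inside the legs and between the midpoints of legs $0$ and $M$. Their potentials do not depend on the orbit, obey \eqref{kinds}, and are not met at any other time. All estimates are uniform in the rearrangement, since $J$ and the $\bt_j$ are bounded.

At the end,
\[
\bx_{k+1}=\Lambda(\bx+\bt_j)+O(\delta^{1/4})\in[-1,1]^d ,
\]
and the pointers are at most $\eh+O(\delta^{1/4})$ in the new unit. The quantities $I$ and $E$ have changed by $O(r^{1/2})$, and the change of units divides them by at least $\lambda\ge8$. So they are at most $(\delta/2)^2$. The position and the velocity of the station's center of mass have changed by $o(1)$ in the original units. Hence for large $k$ the orbit arrives in $\cS_{k+1}$.
\end{proof}

\section{Consequences and Open Questions}\label{sec:open}

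Two known results combine with Theorem A. By \cite[Lemma 1.2 and Theorem A]{FK1}, the singular orbits that meet all but finitely many members of a sequence of Poincar\'e surfaces, whose flux tends to zero, have measure zero. By \cite{Kato}, an $n$-body Schr\"odinger operator with pair potentials in $L^2(\bR^3)+L^\infty(\bR^3)$ is essentially self-adjoint on $C_c^\infty(\bR^{3n})$ and bounded below.

\begin{Corollary}
For the systems of Theorem A:
\begin{enumerate}
\item No sequence of Poincar\'e surfaces with flux tending to zero is eventually met by almost all singular orbits.
\item If $\alpha<3/2$, then the quantum Hamiltonian is essentially self-adjoint and bounded below for every $\hbar>0$, while the classical flow is incomplete on a set of positive measure.
\end{enumerate}
\end{Corollary}

For one particle in a potential that is unbounded below at infinity, a discrepancy between classical and quantum completeness was found by Rauch and Reed \cite{RR}. Here it occurs for short range pair potentials with a weak singularity.

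A positive solution of Simon's problem for all $n$ must therefore use more than Liouville's theorem, the conservation of energy and momentum, the pair structure and the bounds \eqref{bound}. It could use rotational symmetry, homogeneity or analyticity.

We have used the lack of rotational symmetry to keep gates and lanes apart, and we do not know whether Theorem A holds for central potentials. We also do not know the smallest $n$ for which it holds with $\alpha=1$. For Newton's potential the question remains open.

\end{document}
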